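\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,esint}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\res}{res}

\begin{document}
\title[Sharp Sobolev estimates for KFP operators]{Sharp Sobolev theory for Kolmogorov-Fokker-Planck operators with coefficients measurable in time and in the most degenerate variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the operators
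\[
\LL u=\sum_{i,j=1}^q a_{ij}(x,t)u_{x_ix_j}+\langle Bx,\nabla u\rangle-\partial_tu,
\]
where $(a_{ij})$ is bounded and uniformly positive and the drift links $k$ consecutive blocks of space variables. The known $W^{2,p}_X$ estimates require the coefficients to be $VMO$ in all the blocks. We determine how many blocks are really needed. Suppose that the coefficients are $VMO$ in the first $m<k$ blocks and merely measurable in time and in all the other variables. We prove global $W_X^{2,p}$ estimates and the well-posedness of the Cauchy problem for
\[
1<p\le m^2/2,
\]
whatever the ellipticity ratio and the sizes of the blocks. For every other $p\in(1,\infty)$ we construct an operator of this class for which the estimate fails. In particular, the $L^2$ theory needs regularity in two blocks only. The proof uses decoupling for the moment curve to show that the drift averages the coefficients on most intrinsic cylinders.
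\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{The problem and its context}

This paper concerns the Kolmogorov-Fokker-Planck (KFP) operators
\begin{equation}\label{L}
\LL u=\sum_{i,j=1}^q a_{ij}(x,t)\partial^2_{x_ix_j}u+Yu,\qquad Y=\langle Bx,\nabla\rangle-\partial_t,
\end{equation}
on $\R^{N+1}$, under two structural hypotheses.
\begin{itemize}
\item[\textbf{(H1)}] The matrix $A=(a_{ij})$ is measurable and symmetric, and $\nu I\le A\le\nu^{-1}I$ for some $\nu>0$.
\item[\textbf{(H2)}] The space variable splits into blocks, $x=(x^{(1)},\dots,x^{(k)})$ with $x^{(1)}\in\R^q$, and
\[
Bx=(0,B_1x^{(1)},\dots,B_{k-1}x^{(k-1)}),
\]
where every $B_j$ is surjective.
\end{itemize}
We write $v=x^{(1)}$ and $E(t)=e^{-tB}$. For constant $A$, Lanconelli and Polidoro \cite{LP} showed that $\LL$ is left invariant and $2$-homogeneous for the group law and the dilations
\[
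(y,s)\circ(x,t)=(x+E(t)y,t+s),\qquad D(r)(x,t)=(D_rx,r^2t),
\]
where $D_r$ multiplies $x^{(j)}$ by $r^{2j-1}$. We define $Q$ by $\det D_r=r^Q$.

The $L^p$ theory of \eqref{L} with discontinuous coefficients starts with the local estimates of Bramanti, Cerutti and Manfredini \cite{BCM} for $A\in VMO$. For parabolic equations, Krylov \cite{Kr} found that regularity in time is superfluous. The same was shown for KFP operators by Menozzi \cite{Me} when $A$ is continuous in space, and by Dong and Yastrzhembskiy \cite{DY} for kinetic operators with $A$ in $VMO$ with respect to space. Biagi and Bramanti \cite{BB} treated the whole class \textbf{(H1)}-\textbf{(H2)}: if $A$ is measurable in time and $VMO$ in space, global estimates and solvability hold for all $1<p<\infty$. All these results ask for regularity in every space variable. In the uniformly parabolic case one rough space variable can be admitted, under some restrictions \cite{KK}. With no regularity at all, H\"older, Harnack and Aleksandrov estimates have recently been obtained for kinetic operators \cite{HZ,LMM}, but they do not bound second derivatives in $L^p$.

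One may ask whether regularity is needed in the degenerate variables, in which the operator does not diffuse. For kinetic Schauder estimates, Dong and Wang \cite{DW} showed that it is, disproving a conjecture of Henderson and Wang. Their examples have $A=I$, so they leave the $L^p$ question open.

We answer this question for all operators \eqref{L}. For $W^{2,p}_X$ estimates, the number of initial blocks in which $VMO$ regularity must be required is exactly
\[
\min\{k,\lceil\sqrt{2p}\,\rceil\}.
\]
In time and in all the remaining variables, however many they are, the coefficients may be arbitrary measurable functions.

Here is the reason for this number. Let $x'$ denote the first $m$ blocks and $x''$ the others, and suppose that $A=A(x'',t)$. An intrinsic cylinder of radius $r$ projects onto a thin curved tube in the $(x'',t)$ space, whose slope and higher derivatives are prescribed by $x'$. A bounded function can oscillate coherently across only a small fraction of these tubes. We show that the fraction is essentially at most $r^{m^2}$, where $m^2=1+3+\dots+(2m-1)$. On the other cylinders $A$ is \emph{weakly} close to a function of time, although its mean oscillation need not be small. On the exceptional cylinders the second derivatives of a bounded solution can be almost as large as $r^{-2}$. The decisive quantity is therefore $r^{m^2-2p}$.

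The bound on the exceptional cylinders is a higher order relative of velocity averaging \cite{GLPS}. It is a local smoothing estimate in the spirit of Wolff \cite{Wo}; see \cite{BGHS,KLO} for related results on averages over curves. We derive it from the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG} by the iteration of Pramanik and Seeger \cite{PS}. We then run a polynomial approximation scheme, as in \cite{Ca,AL}, below a point-dependent scale, a device used in stochastic homogenization \cite{GNO}. Above that scale we use the De Giorgi-Nash-Moser theory \cite{PP,WZ}, whose small gain gives the endpoint $p=m^2/2$. The passage to partially $VMO$ coefficients and to solvability follows the plan of \cite{Kr,BB}, with the sharp maximal function replaced by a good-$\lambda$ inequality of limited range \cite{CP,AM}. The counterexample is a random multiscale arrangement of overlapping tubes, reminiscent of Nikodym sets.

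\subsection{Structure of the paper}

Section \ref{sec-ass} contains the definitions, the main statements and two tools from harmonic analysis. Section \ref{sec-model} is the core of the paper and deals with coefficients depending on $(x'',t)$ only. In Section \ref{sec-vmo} we add the $VMO$ dependence on $x'$, and in Section \ref{sec-ex} we solve the Cauchy problem. Section \ref{sec-sharp}, which is independent of Sections \ref{sec-model}-\ref{sec-ex}, gives the counterexample.

\subsection{Assumptions and main results}\label{sec-ass}

Put $\|x\|=\max_j|x^{(j)}|_\infty^{1/(2j-1)}$ and
\[
\square_r=\{\|x\|<r\},\qquad \CC_r=\square_r\times(-r^2,r^2),\qquad \CC_r(z)=z\circ\CC_r .
\]
The cylinders $\CC_r(z)$ have measure $cr^{Q+2}$. They are the balls of a quasidistance $d$ which makes $\R^{N+1}$ a space of homogeneous type. Lebesgue measure is invariant under left and right translations. We denote by $\MM$ the uncentered maximal operator over cylinders, and set $\MM_sf=(\MM|f|^s)^{1/s}$. The space $W^{2,p}_X(\Omega)$ consists of the functions $u$ with $u,\nabla_vu,\nabla_v^2u,Yu\in L^p(\Omega)$, with the natural norm. Norms without a domain refer to $\R^{N+1}$.

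Fix $1\le m\le k$, and let $x'=(x^{(1)},\dots,x^{(m)})$ and $x''=(x^{(m+1)},\dots,x^{(k)})$.

\begin{definition}
The $VMO$ modulus of $A$ in the first $m$ blocks is
\[
a_m^\sharp(R)=\sup_{z\in\R^{N+1},\ r\le R}\ \inf_{\bar A}\fint_{\CC_r(z)}|A(x,t)-\bar A(x'',t)|\,dx\,dt,
\]
where $\bar A$ ranges over the bounded measurable matrix functions of $(x'',t)$.
\end{definition}

Our third hypothesis is the following.
\begin{itemize}
\item[\textbf{(H3)}$_m$] $a_m^\sharp(R)\to0$ as $R\to0$.
\end{itemize}
It holds, for instance, if $A$ is uniformly continuous in $x'$, uniformly in $(x'',t)$. The hypothesis of \cite{BB} implies \textbf{(H3)}$_k$.

\begin{theorem}[Global Sobolev estimates]\label{main}
Assume \textup{\textbf{(H1)}}, \textup{\textbf{(H2)}} and \textup{\textbf{(H3)}}$_m$ with $2\le m<k$. There is $p_*=p_*(B,\nu,m)>m^2/2$ such that, for $1<p<p_*$,
\begin{equation}\label{apriori}
\|u\|_{W^{2,p}_X}\le C\big(\|\LL u\|_{L^p}+\|u\|_{L^p}\big)\qquad\text{for all }u\in W^{2,p}_X(\R^{N+1}).
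\end{equation}
The constant depends only on $p,B,\nu,m$ and $a_m^\sharp$. If $m=k$, the same holds for all $1<p<\infty$.
\end{theorem}

The last assertion is essentially the theorem of \cite{BB}, and comes with the proof at no cost.

Let $S_T=\R^N\times(-\infty,T)$ and $\Omega_T=\R^N\times(0,T)$. As in \cite{BB}, an initial datum is a function $g(x)$ belonging to $W_X^{2,p}(\Omega_T)$. The condition $u(\cdot,0)=g$ means that $u-g$, extended by zero for $t<0$, belongs to $W^{2,p}_X(S_T)$.

\begin{theorem}[Well-posedness of the Cauchy problem]\label{cauchy}
Under the hypotheses of Theorem \ref{main}, let $1<p\le m^2/2$ and $0<T<\infty$. For every $f\in L^p(\Omega_T)$ and every initial datum $g$ there is exactly one $u\in W^{2,p}_X(\Omega_T)$ with $\LL u=f$ and $u(\cdot,0)=g$. It satisfies
\[
\|u\|_{W^{2,p}_X(\Omega_T)}\le C\big(\|f\|_{L^p(\Omega_T)}+\|g\|_{W^{2,p}_X(\Omega_T)}\big),
\]
with $C$ depending also on $T$.
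\end{theorem}

\begin{theorem}[Sharpness]\label{sharp}
Let $B$ satisfy \textup{\textbf{(H2)}}, let $1\le m<k$ and let $\max\{1,m^2/2\}<p<\infty$. There is a smooth scalar function $a(x^{(m+1)},t)$, bounded between two positive constants, such that \eqref{apriori} fails for $\LL=a\Delta_v+Y$. For this operator $a^\sharp_m\equiv0$.
\end{theorem}

We shall use two known results. The first is \cite[Theorem 3.1 and Section 5]{AM}, applied to $|F|^{p_0}$.

\begin{theorem}\label{AM}
Let $1\le p_0<p<p_1\le\infty$, $F\in L^{p_0}(\R^{N+1})$ and $g\ge0$. Suppose that on every cylinder $\CC$ we can write $F=F_1+F_2$ with
\[
\Big(\fint_\CC|F_1|^{p_0}\Big)^{1/p_0}\le C_0\inf_\CC g,\qquad
\Big(\fint_\CC|F_2|^{p_1}\Big)^{1/p_1}\le C_0\Big(\inf_\CC\MM_{p_0}F+\inf_\CC g\Big).
\]
Then $\|F\|_{L^p}\le C\|g\|_{L^p}$, where $C$ depends on $C_0$, $B$ and the exponents.
\end{theorem}

The second is the decoupling theorem \cite{BDG}; see also \cite{GLYZ}. The form below follows from the $\ell^2$ inequality at $s=n(n+1)$ by H\"older's inequality and interpolation with $s=\infty$.

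\begin{theorem}\label{dec}
Let $s\ge n(n+1)$, $\varepsilon>0$, and let $K$ be a power of $2$. For $1\le i\le K$ let $f_i\in\mathcal S(\R^n)$ have Fourier support within distance $K^{-n}$ of the arc $\{(\sigma,\dots,\sigma^n):(i-1)/K\le\sigma\le i/K\}$. Then
\[
\Big\|\frac1K\sum_if_i\Big\|_{L^s}^s\le C_{n,s,\varepsilon}\,K^{\varepsilon-n(n+1)/2}\,\frac1K\sum_i\|f_i\|_{L^s}^s .
\]
\end{theorem}

By Fubini's theorem, this also holds in $\R^\ell$, $\ell>n$, when the support condition is imposed on $n$ independent linear functions of the frequency.

\section{Operators with measurable coefficients $a_{ij}(x'',t)$}\label{sec-model}

In Sections \ref{sec-model}-\ref{sec-ex} we assume $2\le m<k$ or $m=k$. We first simplify the coordinates. Choose a basis of linear forms on the last block, pull it back by $-B_{k-1}$, complete it to a basis of forms on the preceding block, and continue in this way. Then $\R^N$ becomes a product of \emph{chains} $\R^\ell$, $\ell\le k$. On each chain $x_i$ belongs to the $i$th block and
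\begin{equation}\label{chain}
(E(\tau)x)_i=\sum_{h\le i}\frac{\tau^{i-h}}{(i-h)!}\,x_h .
\end{equation}
This change of variables acts within the blocks, so it affects hypotheses and conclusions only through constants.

Let $\mathcal A$ be the class of smooth matrices $A(x'',t)$ satisfying \textbf{(H1)} whose derivatives are bounded on every strip $\R^N\times[-T,T]$. Smoothness is only qualitative: the constants in this section depend on $A$ only through $\nu$. The class is preserved by
\[
A\mapsto A_{z,r}=A(z\circ D(r)\,\cdot\,).
\]
For $A\in\mathcal A$ we denote by $Gf$ the solution of $\LL u=f$ that vanishes for large negative times. Our goal is the following result.

\begin{theorem}\label{model}
There is $p_*>\max\{2,m^2/2\}$, which can be taken arbitrarily large if $m=k$, such that the following holds for all $A\in\mathcal A$.
\begin{itemize}
\item[(i)] If $h$ is smooth and $\LL h=0$ in $\CC_1$, then $\|\nabla_v^2h\|_{L^{p_*}(\CC_{1/4})}\le C\|h\|_{L^1(\CC_1)}$.
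\item[(ii)] If $1<p\le2$ and $f\in C_0^\infty$, then $\|\nabla_v^2Gf\|_{L^p}\le C_p\|f\|_{L^p}$.
\end{itemize}
\end{theorem}

\subsection{Known facts on the model operator}

Since $A$ does not depend on $v$, the operator $\LL$ is also in divergence form, and $\LL^*=A:\nabla_v^2-Y$. If $f$ is a Schwartz function with compact support in time, the stochastic representation shows that $Gf$ exists and is a Schwartz function of $x$, locally uniformly in $t$. The maximum principle for $\LL$ and $\LL^*$ gives
\begin{equation}\label{contr}
\|Gf(\cdot,t)\|_{L^s(\R^N)}\le\int_{-\infty}^t\|f(\cdot,\tau)\|_{L^s(\R^N)}\,d\tau,\qquad1\le s\le\infty .
\end{equation}

H\"older norms will always be Euclidean. By \cite{PP,WZ} (see also \cite{AR}), there is $\alpha\in(0,1)$ such that solutions of $\LL h=0$ or $\LL^*h=0$ in $\CC_1$ satisfy
\begin{equation}\label{DG}
\|h\|_{C^\alpha(\CC_{1/2})}\le C\|h\|_{L^1(\CC_1)} .
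\end{equation}
(The usual covering and iteration arguments lead from past cylinders and the $L^2$ norm to this form.) After decreasing $\alpha$, which is then fixed, we also have
\begin{equation}\label{DG2}
\|w\|_{C^\alpha(\CC_{1/2})}\le C\big(\|w\|_{L^1(\CC_1)}+\|\LL w\|_*\big),\qquad \|f\|_*=\Big(\int_{-1}^1\sup_{\square_1}|f|^{3/2}dt\Big)^{2/3}.
\end{equation}
Indeed, suppose $\CC_{2r}(z)\subset\CC_1$ and let $\psi$ be a cutoff between $\CC_r(z)$ and $\CC_{2r}(z)$. By \eqref{contr}, $|G(\psi\LL w)|\le Cr^{2/3}\|\LL w\|_*$. Applying \eqref{DG} to $w-G(\psi\LL w)$ bounds $w$ locally and gives
\[
\osc_{\CC_{\kappa r}(z)}w\le C\kappa^\alpha\osc_{\CC_r(z)}w+Cr^{2/3}\|\LL w\|_*,
\]
which iterates to \eqref{DG2}.

When $A$ depends on $t$ only, there is an explicit fundamental solution $\Gamma(z,\zeta)$, where $z=(x,t)$ and $\zeta=(y,s)$; see \cite{BP} and \cite[Section 2.1]{BB}. It vanishes for $t\le s$. For $0<t-s\le2$ it is, as a function of $y$, a Gaussian probability density with mean $E(s-t)x$ and covariance $O(t-s)$. Off the diagonal it solves the equation in $z$ and the adjoint equation in $\zeta$. Moreover
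\begin{equation}\label{Gamma}
|\partial\,\Gamma(z,\zeta)|\le C\,d(z,\zeta)^{-Q-w}
\end{equation}
for every derivative $\partial$ in $(x,y)$ of total weight $w$, a derivative in the $j$th block having weight $2j-1$.

\subsection{Averages along the drift}

The next lemma is the source of the exponent $m^2$.

\begin{lemma}\label{avg}
Consider a chain $\R^\ell$ with $\ell>m$, and let $\pi x=(x_{m+1},\dots,x_\ell)$. Let $\Phi(y,\tau)$ satisfy $\|\Phi(\cdot,\tau)\|_{C^2(\R^{\ell-m})}\le1$, let $g$ be a first order $y$-derivative of $\Phi$, and put
\[
F(x)=\int_{-1}^1g(\pi E(\tau)x,\tau)\,d\tau .
\]
Then, for $s\ge\ell^2$, $\eta>0$ and $R\ge2$,
\[
\fint_{\square_R}|F|^s\,dx\le C_{s,\eta}R^{\eta-m^2}.
\]
\end{lemma}

\begin{proof}
Let $K$ be a large power of $2$, to be chosen, and let $\gamma=K^{-\ell}$.

\emph{Step I: localization in frequency.} Terms that are $O(1/R)$ uniformly are harmless, because $s\ge m^2$. After mollifying at scale $1/R$ we may therefore assume that $\Phi(\cdot,\tau)$ has Fourier support in $[-R,R]^{\ell-m}$. In each frequency variable take a smooth dyadic partition of unity down to scale $R^{-2\ell}$, and subdivide each dyadic piece into $O(1/\gamma)$ parts. This splits $g$ into $O_K((\log R)^\ell)$ functions $g_\beta$, where $\beta=(\beta_{m+1},\dots,\beta_\ell)$ and $|\beta|_\infty\le2R$, with Fourier support in
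\begin{equation}\label{box}
|\xi_i-\beta_i|\le\gamma|\beta_i|+R^{-2\ell},\qquad m<i\le\ell .
\end{equation}
The multipliers have kernels of $L^1$ norm $O_K(1)$. Since $g$ is a derivative of a bounded function, Bernstein's inequality gives
\[
|g_\beta|\le C_K\min\{1,|\beta|_\infty+R^{-2\ell}\}.
\]
It thus suffices to treat one $g_\beta$ with $|\beta|_\infty\ge1/R$.

Let $\Psi(x)=\psi(D_{1/R}x)$, where $\psi$ is a Schwartz function with compact Fourier support and $|\psi|\ge1$ on $\square_1$. For an interval $J$ set
\[
F_J(x)=\Psi(x)\fint_Jg_\beta(\pi E(\tau)x,\tau)\,d\tau .
\]
For $\delta=1,K^{-1},K^{-2},\dots$, let $\NN(\delta)$ be the average of $\|F_J\|_{L^s}^s$ over the partition of $[-1,1]$ into intervals of length $\delta$. Define also
\[
w_h(\delta)=\max_{i>m}|\beta_i|\delta^{i-h},\qquad
\Pi(\delta)=\prod_{h=1}^m\max\{1,R^{2h-1}w_h(\delta)\}.
\]
By convexity $\NN(\delta)\le\NN(\delta/K)$, and hence for every $\delta$
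\begin{equation}\label{triv}
\Pi(\delta)\NN(\delta)\le K^{m\ell}\,\Pi(\delta/K)\NN(\delta/K).
\end{equation}

\emph{Step II: decoupling.} Call $\delta$ \emph{regular} if both of the following hold:
\begin{itemize}
\item[(a)] there is $i_*$ such that $|\beta_i|\delta^i\le\gamma|\beta_{i_*}|\delta^{i_*}$ for all $i\ne i_*$;
\item[(b)] none of the numbers $R^{2h-1}w_h(\delta)$, $h\le m$, lies in $(1,1/\gamma)$.
\end{itemize}
The nonzero ratios involved in (a), and the numbers in (b), vary monotonically by a factor at least $K$ at each step. So all but $C(\ell)$ values of $\delta$ are regular. We claim that for regular $\delta$
\begin{equation}\label{good}
\Pi(\delta)\NN(\delta)\le C_\varepsilon K^\varepsilon\,\Pi(\delta/K)\NN(\delta/K).
\end{equation}
This is clear if $\Pi(\delta)=1$. Otherwise let $h_0\le m$ be the least $h$ with $R^{2h-1}w_h(\delta)>1$. These numbers increase with $h$, so (b) gives $R^{1-2h}\le\gamma w_h(\delta)$ for all $h\ge h_0$.

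Let $J=[\tau_0,\tau_0+\delta]$, and let $J'=\tau_0+\delta\Theta$ be one of its $K$ subintervals. Apply $E(-\tau_0)^T$ to a point of the Fourier support of $F_{J'}$. By \eqref{chain}, the result has coordinates
\[
\omega_h=\sum_{i\ge h,\ i>m}\xi_i\frac{(\delta\sigma)^{i-h}}{(i-h)!}+O(R^{1-2h}),
\]
for some $\sigma\in\Theta$ and some $\xi$ satisfying \eqref{box}; the error comes from $\Psi$. Using (a), we get
\[
\omega_h=\frac{\beta_{i_*}\delta^{i_*-h}}{(i_*-h)!}\big(\sigma^{i_*-h}+O(\gamma)\big),\qquad h_0\le h<i_* .
\]
Put $n=i_*-h_0\le\ell-1$. For large $K$ the error $O(\gamma)$ is smaller than $K^{-n}$. Theorem \ref{dec} therefore gives
\[
\NN(\delta)\le C_\varepsilon K^{\varepsilon-n(n+1)/2}\NN(\delta/K).
\]
On the other hand $w_h(\delta/K)\ge K^{h-i_*}w_h(\delta)$, and $\sum_{h=h_0}^m(i_*-h)\le n(n+1)/2$. Hence $\Pi(\delta)\le K^{n(n+1)/2}\Pi(\delta/K)$, and \eqref{good} follows.

\emph{Step III: iteration.} After $1+C(\ell)\log R/\log K$ steps we have $\Pi(\delta)=1$. Choose first $\varepsilon$ small and then $K$ large. From \eqref{triv} and \eqref{good},
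\[
\Pi(1)\NN(1)\le CR^{\eta/2}\min\{1,|\beta|_\infty\}^s\,|\square_R| .
\]
Since $\Pi(1)\ge\min\{1,|\beta|_\infty\}^mR^{m^2}$ and $s\ge m$, summing over $\beta$ completes the proof.
\end{proof}

Fix $0\le\varphi\in C_0^\infty(\square_{1/2})$ with integral one. In the rest of this section we write $\bar f(t)=\int f(x,t)\varphi(x)\,dx$. We measure the weak distance of $A$ from a function of time by its \emph{resonance}
\[
\res(A)=\sup\Big\{\Big|\int(A-\bar A)\phi\Big|:\ \operatorname{supp}\phi\subset\CC_{1/2},\ \|\phi\|_{C^\alpha}\le1\Big\},
\]
and we put $\res(z,r)=\res(A_{z,r})$. It vanishes identically when $m=k$.

\begin{proposition}\label{res}
There is $s<\infty$ such that, for all $A\in\mathcal A$, $t\in\R$, $r\le1/2$ and $\eta>0$,
\[
\int_{\square_1}\res((x,t),r)^s\,dx\le C_\eta r^{m^2-\eta}.
\]
\end{proposition}

\begin{proof}
First fix $\phi\in C_0^\infty(\CC_1)$ and a space derivative $\partial_i$. Let
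\[
\Phi(y,\tau)=\int A(D_r(y+y'),t+r^2\tau)\,\phi(y',\tau)\,dy' .
\]
This function depends only on $(y'',\tau)$, and its $C^2$ norm in $y$ is at most $C\|\phi\|_{C^2}$. Since $E(r^2\tau)D_r=D_rE(\tau)$,
\[
\int A_{(x,t),r}\,\partial_i\phi=-\int_{-1}^1\partial_i\Phi(E(\tau)D_{1/r}x,\tau)\,d\tau .
\]
This is zero if $\partial_i$ acts in the first $m$ blocks. Otherwise, freeze the components of $x$ outside the chain containing the $i$th variable, and apply Lemma \ref{avg} on that chain with $R=1/r$. Integrating in the frozen components, we obtain
\begin{equation}\label{onephi}
\int_{\square_1}\Big|\int A_{(x,t),r}\,\partial_i\phi\Big|^{k^2}dx\le C_\eta\|\phi\|_{C^2}^{k^2}\,r^{m^2-\eta}.
\end{equation}

Now take $\psi\in C_0^\infty(\CC_1)$ equal to one on $\CC_{3/4}$, and set
\[
\res'(A)=\sum_i\sum_{\omega\in\mathbb Z^{N+1}}(1+|\omega|)^{-N-4}\Big|\int A\,\partial_i(\psi e^{\mathrm i\omega\cdot\zeta})\,d\zeta\Big| .
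\]
By Minkowski's inequality, $\res'(A_{(x,t),r})$ obeys the bound \eqref{onephi}. Given $\phi$ as in the definition of $\res$, let $\phi_\sigma$ be its mollification at a small scale $\sigma$. The function $\phi_\sigma-\varphi\int\phi_\sigma\,dx$ has mean zero in $x$. It is therefore the $x$-divergence of a field supported in $\CC_{3/4}$ with $C^{N+4}$ norm $O(\sigma^{-N-4})$. Expanding that field in a Fourier series gives
\[
\res(A)\le C\big(\sigma^\alpha+\sigma^{-N-4}\res'(A)\big).
\]
Optimizing in $\sigma$ bounds $\res$ by a fixed positive power of $\res'$, which proves the claim.
\end{proof}

\subsection{Interior estimates}

Let $\mathcal P$ be the space of polynomials in $v$ of degree at most two. We work modulo functions of time, by means of the seminorm
\[
[w]_r=\sup_{|t|<r^2}\osc_{\square_r}w(\cdot,t).
\]

\begin{lemma}\label{step}
There is $\vartheta\in(0,1)$ with the following property. Let $u$ be smooth, $\LL u=f$ in $\CC_1$, and $P\in\mathcal P$. Put $\EE=[u-P]_1$ and $M=\nabla_v^2P$. Then there is $P'\in\mathcal P$ with $|\nabla_v^2P'|\le C\EE$ such that, for $\kappa\le1/8$,
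\[
[u-P-P']_\kappa\le C\big(\kappa^3\EE+\|f-\bar f\|_*+\res(A)^\vartheta(\EE+|M|)\big).
\]
\end{lemma}

\begin{proof}
Let $w=u-P-c(t)$, where $c'=\bar A:M-\bar f$ and $\bar w(0)=0$. Then
\[
\LL w=f-\bar f-(A-\bar A):M .
\]
Testing this equation with $\varphi$ gives
\begin{equation}\label{mean}
|\bar w'(t)|\le C\int_{\square_1}|w-\bar w|\,dx .
\end{equation}
So $|w|\le C\EE$ in $\CC_1$. By \eqref{DG2},
\[
\|w\|_{C^\alpha(\CC_{1/2})}\le C\NN,\qquad \NN=\EE+|M|+\|f-\bar f\|_* .
\]
Let $\bar\LL$ be the operator with matrix $\bar A(t)$, and $\Gamma$ its fundamental solution. With $\tilde w=w+\frac12\langle Mv,v\rangle$ we have
\begin{equation}\label{frozen}
\bar\LL w=f-\bar f-(A-\bar A):\nabla_v^2\tilde w .
\end{equation}

Take $\psi\in C_0^\infty(\CC_{1/2})$ equal to one on $\CC_{1/4}$. For $0<\sigma<1$ let $\Gamma_\sigma=\chi_\sigma(t-s)\Gamma$, where $\chi_\sigma$ increases smoothly from $0$ to $1$ on $[\sigma,2\sigma]$. For $z\in\CC_{1/8}$, integration by parts gives
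\[
-\int\Gamma_\sigma(z,\cdot)\,\bar\LL(\psi w)=\int\chi_\sigma'\,\Gamma(z,\cdot)\,\psi w=w(z)+O(\sigma^{\alpha/2}\NN).
\]
We expand the left-hand side using \eqref{frozen}. The term with $f-\bar f$ is $O(\|f-\bar f\|_*)$. Since $A$ is independent of $v$, the term with $A-\bar A$ equals
\[
\int(A-\bar A):\tilde w\,\nabla_v^2(\psi\Gamma_\sigma)=O(\sigma^{-C}\res(A)\NN).
\]
Here the derivatives of $\Gamma_\sigma$ are controlled by \eqref{Gamma} and, in time, by the adjoint equation. The remaining terms equal $h(z)+O(\sigma\EE)$, where
\[
h(z)=-\int w\,\big(\Gamma(z,\cdot)\bar\LL\psi-2\operatorname{div}_v(\Gamma(z,\cdot)\bar A\nabla_v\psi)\big).
\]
Choosing $\sigma$ as a suitable power of $\res(A)$, we find
\[
|w-h|\le C\big(\|f-\bar f\|_*+\res(A)^\vartheta\NN\big)\quad\text{in }\CC_{1/8}.
\]

The integral defining $h$ extends over $\CC_{1/2}\setminus\CC_{1/4}$. By \eqref{Gamma}, all $x$-derivatives of $h$ are $O(\EE)$ in $\CC_{1/8}$. Since $\bar\LL h=0$ there, so are their first derivatives in $t$. The second order Taylor polynomial $P'$ of $v\mapsto h(v,0,\dots,0)$ therefore satisfies $|\nabla^2_vP'|\le C\EE$ and $[h-P']_\kappa\le C\kappa^3\EE$.
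\end{proof}

Write $\delta_yu(x,t)=u(x+y,t)-u(x,t)$.

\begin{proposition}\label{interior}
Part \textup{(i)} of Theorem \ref{model} holds. Moreover, there are $\mu,c\in(0,1)$ with the following property. If $u$ is smooth, $\LL u=f$ in $\CC_1$ and $F(t)=\sup_{\square_1}|\nabla_xf(\cdot,t)|$, then for $\|y\|\le c$
\begin{equation}\label{besov}
\|\delta_y^3u\|_{L^2(\CC_{1/4})}\le C\|y\|^{2+\mu}\mathcal D,\qquad
\mathcal D=\|u-\bar u\|_{L^1(\CC_1)}+\|F\|_{L^2(-1,1)} .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\kappa\le1/8$ with $C\kappa\le1/2$, where $C$ is the constant of Lemma \ref{step}. Fix $r_0$ such that $\CC_{r_0}(z)\subset\CC_{1/2}$ for all $z\in\CC_{1/4}$, and let $r_j=\kappa^jr_0$.

\emph{Step I: the scale below which there is no resonance.} Let $b=m^2(1-\alpha/8)$, and let $s\ge b$ be as in Proposition \ref{res}. For $z\in\CC_{1/4}$, let $\rho(z)$ be the largest $r_j$ such that
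\[
\res(z,r_i)\le(r_i/r_j)^{b/s}\quad\text{for all }i\ge j,
\]
with $\rho(z)=0$ if there is none. Take $\eta<m^2-b$. By Chebyshev's inequality,
\[
|\{x:\rho(x,t)<r_j\}|\le C\sum_{i\ge j}(r_j/r_i)^br_i^{m^2-\eta}\le Cr_j^{m^2-\eta}.
\]
Consequently
\begin{equation}\label{rho}
\sup_t\int_{\square_{1/4}}\rho(x,t)^{-b}\,dx\le C .
\end{equation}

\emph{Step II: large scales.} Subtract from $u$ a function of time so that the difference $w$ solves $\LL w=f-\bar f$ and $\bar w(0)=0$. Then \eqref{mean} holds, so $\|w\|_{L^1(\CC_1)}\le C\mathcal D$. By \eqref{DG2}, the function $u_z=u(z\circ\cdot)$ satisfies
\begin{equation}\label{large}
[u_z]_r\le Cr^\alpha\mathcal D,\qquad z\in\CC_{1/4},\ r\le r_0 .
\end{equation}

\emph{Step III: small scales.} Fix $z=(x,t)$ with $\rho=\rho(z)>0$, and let $\rho_j=\kappa^j\rho$. Let $F^*$ be the power $2/3$ of the one-dimensional maximal function of $F^{3/2}\mathbf 1_{(-1,1)}$, so that $\|F^*\|_{L^2}\le C\mathcal D$. Starting from $P_0=0$, apply Lemma \ref{step} successively to $\rho_j^{-2}u_z(D(\rho_j)\,\cdot)$. We obtain $P_j\in\mathcal P$ such that $\EE_j=\rho_j^{-2}[u_z-P_j]_{\rho_j}$ and $M_j=|\nabla_v^2P_j|$ satisfy
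\[
\EE_{j+1}\le\tfrac12\EE_j+C\kappa^{j\vartheta b/s}(\EE_j+M_j+F^*(t)),\qquad M_{j+1}\le M_j+C_1\EE_j,
\]
with $C_1\ge1$. The quantity $Z_j=M_j+2C_1\EE_j+F^*(t)$ obeys $Z_{j+1}\le(1+C\kappa^{j\vartheta b/s})Z_j$. Hence $Z_j\le CZ_0$, and then $\EE_j\le C\kappa^{j\mu}Z_0$ for some $\mu\in(0,\alpha/2]$. By \eqref{large}, $Z_0\le C(\rho^{\alpha-2}\mathcal D+F^*(t))$. As $u$ is smooth, $\nabla_v^2P_j\to\nabla_v^2u(z)$. Using \eqref{large} again for the radii $r\ge\rho$, we conclude that
\begin{equation}\label{pointwise}
|\nabla_v^2u(z)|+\sup_{r\le r_0}r^{-2-\mu}\inf_{P\in\mathcal P}[u_z-P]_r\le C\rho(z)^{\alpha/2-2}\big(\mathcal D+F^*(t)\big).
\end{equation}

If $m<k$, set
\[
p_*=\frac{b}{2-\alpha/2}=\frac{m^2}2\cdot\frac{1-\alpha/8}{1-\alpha/4}>\frac{m^2}2\ge2 .
\]
By \eqref{rho}, $\rho^{\alpha/2-2}$ is bounded in $L^{p_*}(\square_{1/4})$, uniformly in $t$. If $m=k$, then $\rho\equiv r_0$ and this holds for any $p_*$. For $f=0$, \eqref{pointwise} now gives (i). In general its right-hand side has $L^2$ norm at most $C\mathcal D$. This gives \eqref{besov}, because $\delta_y^3$ annihilates $\mathcal P$.
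\end{proof}

\subsection{Global estimates}

\begin{proof}[Proof of Theorem \ref{model}\,\textup{(ii)}]
We use the Fourier transform in $x$. Let $\Lambda_l$, $l\in\mathbb Z$, be smooth Littlewood-Paley projections adapted to the dilations $D_r$, with symbols supported in $2^{l-1}\le\|\xi\|\le2^{l+1}$. In Steps I and II we take $f=\Lambda_0f_0$ with $f_0\in C_0^\infty$, and $u=Gf$.

\emph{Step I: low frequencies.} This is a transfer of regularity of the type in \cite{Bo}. On a strip $S_T$ put
\[
|u|_{\pm}^2=\iint\|\xi\|^{\pm2}|\hat u|^2\,d\xi\,dt .
\]
Let $\KK=\Delta_v+Y$. Then $\KK u=g$, where $g=f+\operatorname{div}_v((I-A)\nabla_vu)$. Along the curves $\xi(t)=E(-t)^T\xi_0$,
\[
\hat u(\xi(t),t)=-\int_{-\infty}^te^{-\Theta(t,s)}\hat g(\xi(s),s)\,ds,\qquad \Theta(t,s)=\int_s^t|\xi^{(1)}(\tau)|^2d\tau .
\]
By \textbf{(H2)} and scaling, for both $\xi=\xi(t)$ and $\xi=\xi(s)$,
\[
\Theta(t,s)\ge c|D_{\sqrt{t-s}}\,\xi|^2\ge c\big((t-s)\|\xi\|^2-1\big).
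\]
Thus $\int e^{-\Theta}ds\le C\|\xi(t)\|^{-2}$ and $\int e^{-\Theta}dt\le C\|\xi(s)\|^{-2}$. The Cauchy-Schwarz inequality gives
\[
|u|_+\le C|g|_-\le C\big(\|f\|_{L^2}+\|\nabla_vu\|_{L^2(S_T)}\big).
\]
The energy inequality reads $\nu\|\nabla_vu\|^2_{L^2(S_T)}\le C\|f\|_{L^2}|u|_+$. Combining the two and letting $T\to\infty$, we get
\begin{equation}\label{low}
|u|_+\le C\|f\|_{L^2}.
\end{equation}

\emph{Step II: high frequencies.} Apply \eqref{besov} to every left translate of $u$, square, and integrate over the translations. By the invariance of Lebesgue measure, Sobolev's inequality in $x$ and \eqref{low},
\[
\|y\|^{-2-\mu}\|\delta_y^3u\|_{L^2}\le C\Big(\sup_{|y'|_\infty\le2}\|\delta_{y'}u\|_{L^2}+\sum_{j\le N+1}\|\nabla_x^jf\|_{L^2}\Big)\le C\|f\|_{L^2}.
\]
For $l\ge0$, average the square of $\|\delta_y^3u\|_{L^2}$ over $\|y\|\le c2^{-l}$ and use Plancherel's theorem. This gives $\|\Lambda_lu\|_{L^2}\le C2^{-(2+\mu)l}\|f\|_{L^2}$. Together with \eqref{low}, we have $\|\Lambda_l\nabla_v^2u\|_{L^2}\le C2^{-\mu|l|}\|f\|_{L^2}$ for all $l\in\mathbb Z$.

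\emph{Step III: the case $p=2$.} Since $\mathcal A$ is invariant under dilations, for every $f\in C_0^\infty$ we obtain
\[
\|\Lambda_l\nabla_v^2G\Lambda_jf\|_{L^2}\le C2^{-\mu|l-j|}\|\Lambda_jf\|_{L^2}.
\]
By \eqref{contr}, the series $\sum_jG\Lambda_jf$ converges to $Gf$ in $L^2_{\rm loc}$. Young's inequality for sequences now proves (ii) for $p=2$.

\emph{Step IV: the case $1<p<2$.} For $g\in C_0^\infty$ and $i,j\le q$, let $w=G^*\partial^2_{x_ix_j}g$. By duality $\|w\|_{L^2}\le C\|g\|_{L^2}$. Given $\CC=\CC_r(z)$, let $\psi$ be a cutoff between $\CC_{2r}(z)$ and $\CC_{4r}(z)$, and put $w_1=G^*\partial^2_{x_ix_j}(\psi g)$. The $L^2$ mean of $w_1$ on $\CC_{2r}(z)$ is at most $C\inf_\CC\MM_2g$. The function $w-w_1$ solves the adjoint equation in $\CC_{2r}(z)$, so by \eqref{DG}
\[
\sup_\CC|w-w_1|\le C\Big(\inf_\CC\MM_2w+\inf_\CC\MM_2g\Big).
\]
Theorem \ref{AM} gives $\|w\|_{L^{p'}}\le C\|g\|_{L^{p'}}$, and (ii) follows by duality.
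\end{proof}

\section{Operators with coefficients depending on all the variables}\label{sec-vmo}

\subsection{A Poincar\'e type inequality}

\begin{lemma}\label{poincare}
For every $u\in C_0^\infty$ and every cylinder $\CC_r(z)$ there is an affine function $\ell(v)$ such that
\[
r^{-2}\fint_{\CC_r(z)}|u-\ell|\le C\NN,\qquad\NN=\sup_{R\ge r}\fint_{\CC_R(z)}\big(|\nabla_v^2u|+|Yu|\big).
\]
\end{lemma}

\begin{proof}
We may assume $\CC_r(z)=\CC_1$. Let $\Gamma$ be the fundamental solution of $\KK=\Delta_v+Y$. Split $u=-\int\Gamma\,\KK u$ as $u_1+u_2$, integrating over $\CC_4$ and over its complement respectively. Then $\|u_1\|_{L^1(\CC_1)}\le C\NN$.

By \eqref{Gamma} and a dyadic decomposition, every $x$-derivative of $u_2$ of weight at least $3$ is $O(\NN)$ in $\CC_1$. Since $\KK u_2=0$ there, $\nabla_x\partial_tu_2$ and $\partial_t^2u_2$ are also $O(\NN)$. Taylor's formula gives an affine function $\ell(v)$, a symmetric matrix $M$ and a number $c$ with
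\[
\big\|u-\ell-\tfrac12\langle Mv,v\rangle-ct\big\|_{L^1(\CC_1)}\le C\NN .
\]
Testing against $\nabla_v^2\phi$ and $Y\phi$, where $\phi\in C_0^\infty(\CC_1)$ has integral one, shows that $|M|+|c|\le C\NN$.
\end{proof}

\subsection{$L^p$ estimates}

\begin{proposition}\label{small}
Under the hypotheses of Theorem \ref{main}, let $1<p<p_*$. There are $R,C>0$ such that $\|\nabla_v^2u\|_{L^p}\le C\|\LL u\|_{L^p}$ for all $z^*$ and all $u\in C_0^\infty(\CC_R(z^*))$.
\end{proposition}

\begin{proof}
Choose $1<p_0<p_2<p$ with $p_0\le2$, and let $\delta>a_m^\sharp(R)$. In the definition of $a^\sharp_m$ the infimum can be restricted to $\bar A\in\mathcal A$: project $\bar A$ onto the convex set of matrices allowed by \textbf{(H1)}, and then mollify.

Let $\CC=\CC_r(z)$ be any cylinder. Use the definition on $\CC_{8r}(z)$ if $8r\le R$, and on $\CC_R(z^*)$ otherwise. In both cases we find $\bar A\in\mathcal A$ with
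\[
\int_{\CC_{8r}(z)\cap\CC_R(z^*)}|A-\bar A|\le\delta\,|\CC_{8r}(z)| .
\]
Let $\bar\LL$ and $\bar G$ correspond to $\bar A$. By H\"older's inequality,
\[
\Big(\fint_{\CC_{8r}(z)}|\bar\LL u|^{p_0}\Big)^{1/p_0}\le C\inf_\CC g,\qquad
g=\MM_{p_0}(\LL u)+\delta^{\frac1{p_0}-\frac1{p_2}}\MM_{p_2}(\nabla_v^2u).
\]
Let $\psi$ be a cutoff between $\CC_{4r}(z)$ and $\CC_{8r}(z)$, and put $w=\bar G(\psi\bar\LL u)$. Theorem \ref{model}\,(ii) and \eqref{contr} give
\[
\Big(\fint_\CC|\nabla_v^2w|^{p_0}\Big)^{1/p_0}+r^{-2}\fint_{\CC_{4r}(z)}|w|\le C\inf_\CC g .
\]
Take $\ell$ from Lemma \ref{poincare} on $\CC_{4r}(z)$. On that cylinder $\bar\LL(u-w-\ell)=0$. By Theorem \ref{model}\,(i) and the inequality $|Yu|\le|\LL u|+C|\nabla_v^2u|$,
\[
\Big(\fint_\CC|\nabla_v^2(u-w)|^{p_*}\Big)^{1/p_*}\le C\Big(\inf_\CC\MM_{p_0}(\nabla_v^2u)+\inf_\CC g\Big).
\]
Theorem \ref{AM} and the maximal inequality now yield
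\[
\|\nabla_v^2u\|_{L^p}\le C\|\LL u\|_{L^p}+C\delta^{\frac1{p_0}-\frac1{p_2}}\|\nabla_v^2u\|_{L^p}.
\]
By \textbf{(H3)}$_m$ we can choose $R$ and $\delta$ so that the last term is absorbed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Dilated cutoffs and group mollifiers show that $C_0^\infty$ is dense in $W^{2,p}_X(\R^{N+1})$, so let $u\in C_0^\infty$. Fix a nonzero $\phi\in C_0^\infty(\CC_R)$. Apply Proposition \ref{small} to $u\,\phi(z^{-1}\circ\cdot)$, raise to the power $p$, and integrate in $z$. Since $\nabla_v$ and $Y$ are left invariant,
\[
\|\nabla_v^2u\|_{L^p}\le C\big(\|\LL u\|_{L^p}+\|\nabla_vu\|_{L^p}+\|u\|_{L^p}\big).
\]
The Euclidean interpolation inequality in $v$ removes the gradient, and the equation controls $Yu$.
\end{proof}

\section{Existence results}\label{sec-ex}

\begin{theorem}\label{resolvent}
Under the hypotheses of Theorem \ref{cauchy}, for all large $\lambda$ the operator $\LL-\lambda$ is an isomorphism of $W_X^{2,p}(\R^{N+1})$ onto $L^p(\R^{N+1})$. If $(\LL-\lambda)u=0$ in a strip $S_T$, then $u=0$ in $S_T$.
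\end{theorem}

\begin{proof}
We use Agmon's device, as in \cite[Section 4]{BB}. The operator $\LL+\partial_y^2$, with a new variable $y$ placed in the first block, satisfies the hypotheses of Theorem \ref{main}. Apply that theorem to $u(x,t)\phi(y)e^{\mathrm i\sqrt\lambda y}$, with a fixed nonzero $\phi\in C_0^\infty(\R)$. We get
\[
\|u\|_{W^{2,p}_X}+\lambda\|u\|_{L^p}\le C\big(\|(\LL-\lambda)u\|_{L^p}+(1+\sqrt\lambda)\|u\|_{L^p}\big),
\]
and the last term is absorbed for large $\lambda$. The estimate is uniform along the segment joining $\LL$ to $\KK$.

By \cite[Section 4.2]{BB}, for large $\lambda$ the operator $\KK-\lambda$ is an isomorphism of $W^{2,p}_X(S_T)$ onto $L^p(S_T)$ for every $T\le\infty$. So both assertions hold for $\KK$. Apply the method of continuity, first on the whole spaces and then on the closed subspaces of functions vanishing in $S_T$. This gives both assertions for $\LL$.
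\end{proof}

\begin{proof}[Proof of Theorem \ref{cauchy}]
Replacing $f$ by $f-\LL g$, we may assume $g=0$. By Theorem \ref{resolvent}, the function $u=e^{\lambda t}(\LL-\lambda)^{-1}(e^{-\lambda t}f\mathbf 1_{\Omega_T})$ is a solution and satisfies the estimate.

For uniqueness, let $u$ be a solution with $f=0$, extended by zero for $t<0$, and put $w=e^{-\lambda t}u$. The function $\tilde w=(\KK-\lambda)^{-1}(\mathbf 1_{S_T}(\KK-\lambda)w)$ belongs to $W^{2,p}_X(\R^{N+1})$ and equals $w$ in $S_T$. Hence $(\LL-\lambda)\tilde w=0$ in $S_T$, and $w=0$ by Theorem \ref{resolvent}.
\end{proof}

\section{Sharpness of the range of exponents}\label{sec-sharp}

We work first on a single chain $\R^n$, $n=m+1$, with $E$ as in \eqref{chain}. Consider the equation
\begin{equation}\label{ce}
\TT u=(1+g(x_n,t))\,\partial_1^2u,\qquad\TT=\partial_t+\sum_{j=1}^mx_j\partial_{j+1},
\end{equation}
where $0\le g\in C_0^\infty(\R^2)$. Let $P_{t,s}$ be its evolution operator, and write $\langle x\rangle=(1+|x|^2)^{1/2}$. The function $\exp(\kappa\langle E(s-t)x-x_0\rangle)$ is annihilated by $\TT$. Using it as a barrier, for $\kappa\in\R$ and $0\le t-s\le3$ we get
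\begin{equation}\label{barrier}
P_{t,s}\big(e^{\kappa|\cdot-x_0|}\big)(x)\le C_\kappa\exp\Big(C_\kappa\int_s^t\sup_{x_n} g\,d\tau\Big)\,e^{\kappa|E(s-t)x-x_0|}.
\end{equation}

The function $g$ will be a sum of short, narrow bumps. A bump imprints its profile on the solution along all the trajectories that cross it. These trajectories then fan out into disjoint tubes, and the construction is repeated inside each tube. Since one bump serves many tubes, the total mass of the bumps can be kept small.

\subsection{Construction of the coefficient}

Fix a nonzero even $\chi\in C_0^\infty(-1,1)$, with $0\le\chi\le1$, nonincreasing on $[0,1]$. Fix also $0\le\beta\in C_0^\infty(-1,0)$ with integral one. Let $\|U_0\|_\circ=\int|U_0|e^{-|x|}dx$.

If $U$ solves \eqref{ce} with $g=0$ and bounded datum $U_0$ at $t=0$, the Gaussian kernel gives
\begin{equation}\label{U}
|\partial U(x,t)|\le C\|U_0\|_\circ\,e^{C_1|x|},\qquad1\le t\le2,
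\end{equation}
for all derivatives $\partial$ in $(x,t)$ of order at most three. For $U_0=\chi(x_n)$, the solution is a Gaussian mollification of $\chi$ evaluated at $(E(-t)x)_n$, and so $\partial_1^2U(0,t)<0$. By \eqref{U} and continuity there are $\varepsilon_0,c_0,c_1\in(0,1/10)$ such that
\begin{equation}\label{signal}
\|U_0-\chi(x_n)\|_\circ\le\varepsilon_0\ \Longrightarrow\ |\partial_1^2U|\ge c_0\ \text{ on }\{|x|_\infty\le2c_1\}\times[1,2].
\end{equation}

By the assumption on $p$, we can fix $\gamma$ with
\[
0<\gamma<\min\{2,2m-1\},\qquad2p>m^2+2-\gamma .
\]
We shall choose $\theta\in(0,1)$ small, and then $r$ small. Put $h=r^{2m+2}$, $I=\lfloor r^{-\gamma}\rfloor$, and $t_i=1+8ir^2$ for $1\le i\le I$. Let $\Lambda$ be the set of points $\lambda=(0,\dots,0,\lambda_m,\lambda_n)$ with
\[
\lambda_m\in3r^{2m-1}\mathbb Z,\qquad\lambda_n\in10r^2\mathbb Z,\qquad|\lambda|_\infty\le c_1 .
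\]
It has at least $cr^{-2m-1}$ elements. The basic pattern has one bump for each value of $\lambda_n$:
\[
g_*(x_n,t)=\frac\theta h\,\beta\Big(\frac th\Big)\sum_{\lambda_n}\chi\Big(\frac{x_n-\lambda_n}{r^{2m+1}}\Big).
\]

Fix an integer $L\ge1$. We define a tree of \emph{cells}, starting with the origin as the only cell of generation $0$. A cell of generation $j$ is a point $z\in\R^{n+1}$. Its time component is its \emph{birth time}, and its \emph{own coordinates} $(x,t)$ denote the point $z\circ D(r^j)(x,t)$. In these coordinates its \emph{territory} is $\{|x_n|<1,\ 1<t<2\}$. If $j<L$, then, again in its own coordinates:
\begin{itemize}
\item the cell has $I$ \emph{slots} $J=[t_i-h,t_i]$, said to be of generation $j$, and each slot carries a \emph{shift} $y_J\in[-c_1,c_1]^n$;
\item its \emph{children} are the points $(y_J+\lambda,t_i)$, with $\lambda\in\Lambda$ and $1\le i\le I$;
\item for each slot it contributes to $g$ the term $g_*(x_n-(E(t-t_i)y_J)_n,\,t-t_i)$.
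\end{itemize}
Cells with the same birth time have the same slots, as intervals of the time axis, and use the same shifts. The shifts of distinct slots are independent and uniformly distributed. We denote expectation over the shifts by $\mathbb E$. Unless stated otherwise, constants below are independent of $\theta$, $r$ and $L$.

For small $r$, the territories of the children and the supports of the contributions lie in the territory of the parent. Children from the same slot have disjoint territories, because
\[
|\lambda_n-\lambda_n'+\tau(\lambda_m-\lambda'_m)|>2r^{2m+1}\quad\text{for }\lambda\ne\lambda',\ r^2<\tau<2r^2 .
\]
By induction, the territories of each generation are pairwise disjoint, and distinct slots are disjoint. In particular
\begin{equation}\label{height}
0\le g\le\theta\|\beta\|_{L^\infty}/h\qquad\text{independently of }L .
\end{equation}

Let $J=[s_0,s_1]$ be a slot of generation $j$. It has the following two properties.
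\begin{itemize}
\item[(P1)] On $J$ we have $g\le G_J(t)$, where $\int_JG_J\,dt=\theta r^{2j}$. The mean of $g(\cdot,t)$ over any interval of length $r^{j(2m+1)}$ is at most $Cr^{2m-1}G_J(t)$.
\item[(P2)] On $J$ we have $g(x_n,t)=\tilde g(x_n-y(t)_n,t)$, where $y(t)=E(t-s_1)D_{r^j}y_J$ and $\tilde g$ depends only on the shifts of earlier slots.
\end{itemize}
For (P1), note that such an interval meets at most two territories of generation $j$, each containing at most $r^{-2}$ bumps of relative width $2r^{2m+1}$. Property (P2) holds because all these territories use the same shift.

\subsection{Transfer of oscillation to the next generation}

Let $u$ solve \eqref{ce} for $t>0$ with a fixed datum $u_0\in C_0^\infty(\R^n)$ such that $\|u_0-\chi(x_n)\|_\circ\le\varepsilon_0$. Call a cell of generation $j$ \emph{good} if, in its own coordinates,
\[
\big\|H^{-1}(u(\cdot,0)-c)-\chi(x_n)\big\|_\circ\le\varepsilon_0
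\]
for some real numbers $c$ and $H$ with $|H|\ge(c_0\theta)^j$. This depends only on the shifts of the slots preceding its birth. The initial cell is good.

\begin{lemma}\label{transfer}
There are $\theta$ and $r_0$ such that the following holds for $r<r_0$ and every $L$. Conditionally on the shifts preceding the birth of a good cell, each of its children is good with probability at least $1/2$.
\end{lemma}

\begin{proof}
We use the coordinates of the cell and count generations from it. Replace $u$ by $(u-c)/H$, and let $\mathbb E$ denote the conditional expectation. The slots meeting $(0,2)$ all lie in $(1,2)$, and at most $I^{j+1}$ of them are of generation $j$.

Let $U$ solve the equation with $g=0$ and $U(\cdot,0)=u(\cdot,0)$. It satisfies \eqref{U} and the conclusion of \eqref{signal}. The error $e=u-U$ vanishes for $0\le t\le1$, and
\begin{equation}\label{err}
\TT e=(1+g)\partial_1^2e+g\,\partial_1^2U .
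\end{equation}

\emph{Step I: the error is small on average.} Let $W=\exp(-\kappa\langle E(-t)x\rangle)$, with $\kappa$ so large that $We^{3C_1|x|}\le e^{-|x|}$ for $0\le t\le2$. Then
\[
\TT W=0,\qquad|\partial_1^2W|\le CW,\qquad W(x+y,t)\le e^{C_2|y|}W(x,t).
\]
Put $\phi(t)=\int|e|W\,dx$. Since $g$ does not depend on $x_1$, Kato's inequality and \eqref{err} give
\begin{equation}\label{kato}
\phi'\le C\phi+C\int g\,(|e|+|\partial_1^2U|)\,W\,dx .
\end{equation}

Let $J=[s_0,s_1]$ be a slot of generation $j$, and put $\varrho=r^j$ and $f=|e(\cdot,s_0)|$. By Duhamel's formula, \eqref{barrier} and (P1), we have $|e(\cdot,t)|\le P_{t,s_0}f+Ce^{3C_1|x|}$ on $J$. By (P1), the integral in \eqref{kato} is therefore at most
\[
\int g\,W\,P_{t,s_0}f\,dx+Cr^{2m-1}G_J(t).
\]
Let $\tilde P$ be the evolution operator associated with $\tilde g$. By (P2) and a translation,
\[
\int g\,W\,P_{t,s_0}f\,dx\le C\int\tilde g\,W\,\tilde P_{t,s_0}\big[f(\cdot+y(s_0))\big]\,dx .
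\]
The objects $f$, $\tilde g$ and $\tilde P$ are independent of $y_J$. Averaging over $y_J$, which we denote by $\mathbb E_J$, gives
\[
\mathbb E_Jf(x+y(s_0))\le C\varrho^{-n^2}\int f(x_0)\,e^{-(C_2+1)|D_{1/\varrho}(x-x_0)|}\,dx_0 .
\]
Apply \eqref{barrier} at scale $\varrho$, where the time integral of $\sup\tilde g$ is at most $\theta$. Use also $W(x,t)\le W(x_0,s_0)e^{C_2|E(s_0-t)x-x_0|}$. We obtain
\begin{align*}
\mathbb E_J\int g\,W\,P_{t,s_0}f\,dx
&\le C\iint f(x_0)W(x_0,s_0)\,\tilde g(x_n,t)\,\varrho^{-n^2}e^{-|D_{1/\varrho}(E(s_0-t)x-x_0)|}\,dx\,dx_0\\
&\le Cr^{2m-1}G_J(t)\,\phi(s_0),
\end{align*}
the last step by (P1). Integrating \eqref{kato} over $J$ gives
\[
\mathbb E\phi(s_1)\le e^{C|J|}\Big(\mathbb E\phi(s_0)+Cr^{2j+2m-1}\big(1+\mathbb E\phi(s_0)\big)\Big).
\]
Between slots, $\phi'\le C\phi$. For small $r$ we have $Ir^2\le1/2$, so $\sum_jI^{j+1}r^{2j+2m-1}\le2r^{2m-1-\gamma}$. It follows that, at the left endpoint of every slot,
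\begin{equation}\label{annealed}
\mathbb E\phi(s_0)\le Cr^{2m-1-\gamma}.
\end{equation}

\emph{Step II: the bump leaves its profile.} Let $\bar z=(\bar x,s_1)$, with $\bar x=y_J+\lambda$, be a child born at the end of a slot $J=[s_0,s_1]$ of generation $0$. Put $H'=\theta\,\partial_1^2U(\bar z)$. By \eqref{signal} and \eqref{U}, $c_0\theta\le|H'|\le C\theta$.

Let $\zeta\in\R^n$ be a random point with density proportional to $e^{-|\zeta|}$. Let $X_s$ be the diffusion associated with \eqref{ce}, run backward in time from $X_{s_1}=\bar x+D_r\zeta$. Then
\[
X_s=E(s-s_1)X_{s_1}+Z_s .
\]
The first component of $Z$ is a martingale with quadratic variation at most $2(h+\theta)$ on $J$. Its maximum modulus $Z^*$ is therefore sub-Gaussian, and the other components of $Z$ are bounded by $hZ^*$. Let $\mathbf E$ denote expectation over $\zeta$ and the diffusion. By \eqref{err},
\[
u(X_{s_1},s_1)=U(X_{s_1},s_1)+\mathbf E\Big[e(X_{s_0},s_0)+\int_J(g\,\partial_1^2U)(X_s,s)\,ds\ \Big|\ \zeta\Big].
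\]
We estimate the three terms, taking $r$ small enough for the exponential moments of $r|\zeta|$ below to be bounded.

First, \eqref{U} gives $\mathbf E|U(X_{s_1},s_1)-U(\bar z)|\le Cr$.

Second, by (P2) the law of $\tilde X=X_{s_0}-y(s_0)$ does not depend on $y_J$, while $y(s_0)$ has a bounded density with bounded support. Hence
\[
\mathbb E_J\mathbf E|e(X_{s_0},s_0)|\le C\phi(s_0)\,\mathbf Ee^{C|\tilde X|}\le C\phi(s_0).
\]

Third, $|X_s-\bar x|\le C(h+r|\zeta|+Z^*)$ on $J$. By \eqref{U} and (P1), replacing $\partial_1^2U(X_s,s)$ with $\partial_1^2U(\bar z)$ costs at most $C\theta(r+\sqrt\theta)$ in the mean. Moreover, since $h=r^{2m+2}$,
\[
(X_s-y(s))_n-\lambda_n=r^{2m+1}\big(\zeta_n+O(r(1+|\zeta|+Z^*))\big).
\]
Outside an event of probability $O(\sqrt r)$ we have $|\zeta|+Z^*\le r^{-1/2}$. Then the path meets no bump other than the one centered at $\lambda_n$. Since $0\le\int_Jg\,ds\le\theta$ always, we get
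\[
\mathbf E\Big|\int_Jg(X_s,s)\,ds-\theta\chi(\zeta_n)\Big|\le C\theta\sqrt r .
\]

Combining these bounds with \eqref{annealed}, in the coordinates of the child we have
\[
\mathbb E\Big\|\frac{u(\cdot,0)-U(\bar z)}{H'}-\chi(x_n)\Big\|_\circ\le C\sqrt\theta+\frac C\theta\big(\sqrt r+r^{2m-1-\gamma}\big).
\]
Choose $\theta$, and then $r_0$, so that the right-hand side is at most $\varepsilon_0/2$. In the original normalization the amplitude of the child is $HH'$, so Markov's inequality concludes the proof.
\end{proof}

\subsection{Failure of the estimate}

\begin{proof}[Proof of Theorem \ref{sharp}]
By Lemma \ref{transfer}, the expected number of good cells of generation $L$ is at least $(I\,\#\Lambda/2)^L\ge(cr^{-\gamma-2m-1})^L$. Fix shifts for which there are at least this many, and call $g_L$ and $u_L$ the resulting coefficient and solution.

In the coordinates of such a cell, $g_L=0$ for $0<t<2$. By \eqref{signal}, in the original coordinates we have $|\partial_1^2u_L|\ge c_0(c_0\theta r^{-2})^L$ on a subset of its territory of measure $cr^{L(n^2+2)}$. The territories are disjoint, and $n^2-2m-1=m^2$. Therefore
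\begin{equation}\label{blow}
\int_1^2\!\!\int_{\R^n}|\partial_1^2u_L|^p\,dx\,dt\ge c\big(c\,\theta^p\,r^{m^2+2-\gamma-2p}\big)^L .
\end{equation}
The exponent of $r$ is negative. Fix $r<r_0$ so small that the right-hand side tends to infinity with $L$. From now on constants may depend on $\theta$ and $r$. By \eqref{height} and \eqref{barrier}, $g_L\le C$ and $|u_L|\le Ce^{-|x|}$ for $0\le t\le3$, uniformly in $L$.

Now let $B$ be general. Choose a nonzero linear form $\ell_n$ on the block $x^{(n)}$, and set $\ell_j=-\ell_{j+1}\circ B_j$ for $j<n$. These forms are nonzero by \textbf{(H2)}, and we normalize them so that $|\ell_1|=1$. Use $x_j=\ell_j(x^{(j)})$, $j\le n$, as coordinates. Complete them by further linear coordinates $y$, chosen so that the coordinates of the first block are orthonormal. Then $u_L$, regarded as independent of $y$, solves $\LL_Lu_L=0$, where $\LL_L=(1+g_L)\Delta_v+Y$.

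Let $w_L=\eta(t)\psi(y)u_L$, where $\eta\in C_0^\infty(0,3)$ equals one on $[1,2]$ and $\psi$ is a nonzero test function (omitted if $N=n$). Then $w_L\in W^{2,p}_X(\R^{N+1})$. Since $\nabla_v\psi\cdot\nabla_vu_L=0$, we have $\LL_Lw_L=u_L\,\LL_L(\eta\psi)$. Thus $\|\LL_Lw_L\|_{L^p}+\|w_L\|_{L^p}$ is bounded, whereas $\|\nabla_v^2w_L\|_{L^p}\to\infty$ by \eqref{blow}.

Finally, put
\[
a=1+\sum_{L\ge1}g_L(x_n,t-3L).
\]
The terms have disjoint supports in time, so $a$ is smooth and $1\le a\le C$. The functions $w_L(x,t-3L)$ show that \eqref{apriori} fails for $a\Delta_v+Y$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR} F. Anceschi, A. Rebucci, \emph{A note on the weak regularity theory for degenerate Kolmogorov equations}, J. Differential Equations 341 (2022).

\bibitem{AM} P. Auscher, J. M. Martell, \emph{Weighted norm inequalities, off-diagonal estimates and elliptic operators. Part I}, Adv. Math. 212 (2007).

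\bibitem{AL} M. Avellaneda, F.-H. Lin, \emph{Compactness methods in the theory of homogenization II}, Comm. Pure Appl. Math. 42 (1989).

\bibitem{BGHS} D. Beltran, S. Guo, J. Hickman, A. Seeger, \emph{Sobolev improving for averages over curves in $\R^4$}, Adv. Math. 393 (2021).

\bibitem{BB} S. Biagi, M. Bramanti, \emph{Global Sobolev theory for Kolmogorov-Fokker-Planck operators with coefficients measurable in time and $VMO$ in space}, arXiv:2405.09358.

\bibitem{Bo} F. Bouchut, \emph{Hypoelliptic regularity in kinetic equations}, J. Math. Pures Appl. 81 (2002).

\bibitem{BDG} J. Bourgain, C. Demeter, L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016).

\bibitem{BCM} M. Bramanti, M. C. Cerutti, M. Manfredini, \emph{$L^p$ estimates for some ultraparabolic operators with discontinuous coefficients}, J. Math. Anal. Appl. 200 (1996).

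\bibitem{BP} M. Bramanti, S. Polidoro, \emph{Fundamental solutions for Kolmogorov-Fokker-Planck operators with time-depending measurable coefficients}, Math. Eng. 2 (2020).

\bibitem{Ca} L. A. Caffarelli, \emph{Interior a priori estimates for solutions of fully non-linear equations}, Ann. of Math. 130 (1989).

\bibitem{CP} L. A. Caffarelli, I. Peral, \emph{On $W^{1,p}$ estimates for elliptic equations in divergence form}, Comm. Pure Appl. Math. 51 (1998).

\bibitem{DW} H. Dong, W. Wang, \emph{Several counterexamples to kinetic Schauder estimates}, arXiv:2607.20682.

\bibitem{DY} H. Dong, T. Yastrzhembskiy, \emph{Global $L_p$ estimates for kinetic Kolmogorov-Fokker-Planck equations in nondivergence form}, Arch. Ration. Mech. Anal. 245 (2022).

\bibitem{GNO} A. Gloria, S. Neukamm, F. Otto, \emph{A regularity theory for random elliptic operators}, Milan J. Math. 88 (2020).

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame, R. Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. 76 (1988).

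\bibitem{GLYZ} S. Guo, Z. K. Li, P.-L. Yung, P. Zorin-Kranich, \emph{A short proof of $\ell^2$ decoupling for the moment curve}, Amer. J. Math. 143 (2021).

\bibitem{HZ} Z. Hao, X. Zhang, \emph{Harnack estimates for nondivergence kinetic equations}, arXiv:2609.15534.

\bibitem{KK} D. Kim, N. V. Krylov, \emph{Parabolic equations with measurable coefficients}, Potential Anal. 26 (2007).

\bibitem{KLO} H. Ko, S. Lee, S. Oh, \emph{Sharp smoothing properties of averages over curves}, Forum Math. Pi 11 (2023).

\bibitem{Kr} N. V. Krylov, \emph{Parabolic and elliptic equations with VMO coefficients}, Comm. Partial Differential Equations 32 (2007).

\bibitem{LP} E. Lanconelli, S. Polidoro, \emph{On a class of hypoelliptic evolution operators}, Rend. Sem. Mat. Univ. Politec. Torino 52 (1994).

\bibitem{LMM} A. Loher, C. Mooney, C. Mouhot, L. Niebel, L. Silvestre, Y. Zhu, \emph{An Aleksandrov estimate for kinetic equations with rough coefficients}, arXiv:2610.13921.

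\bibitem{Me} S. Menozzi, \emph{Martingale problems for some degenerate Kolmogorov equations}, Stochastic Process. Appl. 128 (2018).

\bibitem{PP} A. Pascucci, S. Polidoro, \emph{The Moser's iterative method for a class of ultraparabolic equations}, Commun. Contemp. Math. 6 (2004).

\bibitem{PS} M. Pramanik, A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007).

\bibitem{WZ} W. Wang, L. Zhang, \emph{The $C^\alpha$ regularity of weak solutions of ultraparabolic equations}, Discrete Contin. Dyn. Syst. 29 (2011).

\bibitem{Wo} T. Wolff, \emph{Local smoothing type estimates on $L^p$ for large $p$}, Geom. Funct. Anal. 10 (2000).

\end{thebibliography}
\end{document}
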